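\documentclass{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{{\mathbb{T}^d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dive}{\mathrm{div}}

\title{Loss of smoothness and the critical growth exponent in monotone Mean Field Games with isotropic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Second order Mean Field Games with quadratic Hamiltonian have classical solutions for every local coupling $g(x,t,m)$ that is bounded from below, however fast it grows. We prove that among the model Hamiltonians $\frac1\gamma(1+|p|^2)^{\gamma/2}$, only the quadratic one has this property in all dimensions, even if $g$ is smooth and increasing in $m$. For $\gamma>2$ we find the exact threshold in every dimension $d\ge1$: couplings that grow like $m^r$ always give classical solutions if $r<\gamma'/d$, and may give none if $r>\gamma'/d$. For $\gamma<2$ the threshold is of order $1/d$ as $d\to\infty$. When $\gamma>2$, smoothness also fails for the ergodic problem with coupling $V(x)+k(x)m^r$, already in the plane. The singular equilibria come from self-similar supersolutions of the backward heat equation whose optimal drift concentrates the population.
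\end{abstract}

\noindent
{\footnotesize \textbf{AMS-Subject Classification} 35Q89, 35B44, 35B65, 35F21, 35K55.}\\
{\footnotesize \textbf{Keywords}. Mean Field Games, local couplings, Hopf-Cole transformation, self-similar singularities, critical exponent.}

\section{Introduction}

This paper is about the growth conditions on the coupling $g$ that are needed to solve, in the classical sense, the Mean Field Games system \cite{LL}
\begin{equation}\label{mfg}\tag{MFG}
\begin{cases}
-\partial_t u-\Delta u+H(Du)=g(x,t,m)&\text{ in }Q_T=\T\times(0,T),\\
\partial_t m-\Delta m-\dive(m\,DH(Du))=0&\text{ in }Q_T,\\
m(0)=m_0,\quad u(T)=u_T&\text{ in }\T,
\end{cases}
\end{equation}
and its ergodic version. Throughout, $H$ is the model Hamiltonian
\begin{equation}\label{H}\tag{$H$}
H(p)=\frac1\gamma(1+|p|^2)^{\gamma/2},\qquad \gamma>1,\qquad \gamma'=\frac{\gamma}{\gamma-1}.
\end{equation}
A solution is \emph{classical} if $u,m\in C^{2,1}(\overline Q_T)$ and $m\ge0$.

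\medskip
{\bf The time-dependent problem. }When $\gamma=2$, the Hopf-Cole transformation bounds $m$ in terms of $\inf g$ and of the data $m_0,u_T$. Classical solutions then exist in every dimension, whatever the growth of $g$ and its dependence on $(x,t)$. This goes back to P.-L. Lions and to Cardaliaguet, Lasry, Lions and Porretta \cite{CLLP}, see also \cite{CP}. For other values of $\gamma$, weak solutions are available in great generality \cite{P,CGPT}. Unless $\gamma$ is close to $1$, the theory of classical solutions on arbitrary time intervals restricts the growth of $g$. For $g\sim m^r$, upper bounds on $r$ were found by Gomes, Pimentel and S\'anchez-Morgado \cite{GPS1,GPS2}. Cirant and Goffi \cite{CG} relaxed them by means of maximal regularity for Hamilton-Jacobi equations. If nothing is known about $g$ except that $|g|\le C(1+m^r)$, they require $r<\gamma'/d$ when $\gamma\le2$, and $r<2/((d+2)(\gamma-1)-2)$ when $\gamma\ge2$. Maximal regularity has since been sharpened in \cite{C25,KZ}, and the resulting state of the art is surveyed in \cite{G26}. Non-existence results, such as \cite{C16,CGh}, concern decreasing couplings, which reward aggregation.

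It is natural to ask whether the quadratic case shows the general behaviour, so that growth restrictions on increasing couplings are only an effect of the methods. This is conjectured in \cite{CG} for $g=g(m)$; see also \cite[Remark 12]{CP} and \cite{G26}. We answer the question for couplings that may depend on $(x,t)$, which is the class covered by the quadratic theory. The answer is negative for every $\gamma\neq2$.

Our couplings satisfy the monotonicity and growth assumption of \cite{CG}, uniformly in $(x,t)$. Precisely, for some $k_0,C>0$,
\begin{equation}\label{M}\tag{$M_r$}
g-k_0m^r\in C^\infty\big(\overline Q_T\times[0,\infty)\big),\qquad C^{-1}m^{r-1}\le \partial_m g(x,t,m)\le Cm^{r-1}\quad\text{for }m>0.
\end{equation}
In particular $g$ is bounded from below and $|g|\le C(1+m^r)$. Our first result concerns the superquadratic regime.

\begin{thm}\label{super}
Let $\gamma>2$, $d\ge1$, $T>0$ and
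\[
r>\frac{\gamma'}{d}.
\]
There is a coupling $g$ satisfying \eqref{M} such that \eqref{mfg}, with $m_0\equiv1$ and $u_T\equiv0$, has no classical solution. The system has a distributional solution with $mH(Du)\in L^1$ and $m\,g(\cdot,m)\in L^1$. This solution is smooth except at $(0,T/2)$, and near that point
\[
C^{-1}\big(|x|+|t-T/2|^{1/2}\big)^{-\gamma'/r}\le m(x,t)\le C\big(|x|+|t-T/2|^{1/2}\big)^{-\gamma'/r}.
\]
\end{thm}

Thus a uniform population of congestion-averse agents can reach infinite density in finite time, even on the circle. The same happens below quadratic growth if the dimension is large, but for a different reason.

\begin{thm}\label{sub}
Let $1<\gamma<2$. There is $C_\gamma>0$ such that the conclusions of Theorem \ref{super} hold whenever $T>0$, $d\ge C_\gamma$ and $r\ge C_\gamma/d$.
\end{thm}

The exponent in Theorem \ref{super}, and the order $1/d$ in Theorem \ref{sub}, cannot be improved.

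\begin{thm}\label{exist}
Let $g$ be locally H\"older continuous on $\overline Q_T\times[0,\infty)$, and let $u_T,m_0\in C^3(\T)$, with $m_0$ a probability density. Then \eqref{mfg} has a classical solution in each of the following cases:
\begin{itemize}
\item[(i)] $\gamma>1$ and $|g|\le C(1+m^r)$ for some $0<r<\gamma'/d$;
\item[(ii)] $\gamma=2$ and $g$ is bounded from below.
\end{itemize}
\end{thm}

Case (ii) is the known result recalled above. For $\gamma\le2$, case (i) is essentially \cite[Theorem 1.5]{CG}. We give a short proof of both. For $\gamma>2$ the critical exponent is therefore exactly $\gamma'/d$. It tends to $2/d$ as $\gamma\downarrow2$, although there is no restriction at $\gamma=2$. The three theorems together give the following characterization.

\begin{cor}
Let $\gamma>1$. The system \eqref{mfg} has a classical solution in every dimension, for all smooth data and all smooth couplings that are increasing in $m$ and of polynomial growth, if and only if $\gamma=2$.
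\end{cor}

Smoothness also fails for couplings in product form, where the intensity of congestion is a regular function that vanishes at one point.

\begin{thm}\label{weights}
Let $\gamma>2$, $d\ge1$, let $N\ge0$ be an integer and let $r>(2N+1)\gamma'/d$. There are $V\in C^\infty(\overline Q_T)$ and $k\in C^N(\overline Q_T)$, with $k$ positive except at one point, such that \eqref{mfg} with
\[
g=V(x,t)+k(x,t)\,m^r,\qquad m_0\equiv1,\qquad u_T\equiv0
\]
has no classical solution. The same is true for $g=V+k\,e^m$ with a suitable nonnegative $k\in C^\infty(\overline Q_T)$. If $1<\gamma<2$ and $d\ge C_\gamma$, these statements hold with $C_\gamma/d$ in place of $\gamma'/d$.
\end{thm}

The proofs follow a common scheme. We first choose the value function, and let it drive the Fokker-Planck equation. The scaling of the system suggests taking $u$ homogeneous, or discretely homogeneous, of degree
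\[
a=2-\gamma'
\]
with respect to parabolic dilations. The drift is then scale-critical, and $m$ behaves like a power of the distance from the singular point. If $m$ is unbounded and $-\partial_tu-\Delta u+H(Du)$ is positive, the latter can be written as an increasing function of $m$. The Lasry-Lions argument then excludes any classical solution. Self-similar drifts have been used to produce unbounded solutions of linear equations, for instance in \cite{BCCS}. Here, however, the drift has to be the optimal feedback for a \emph{positive} cost, and for $\gamma=2$ this is impossible.

Two mechanisms make it possible when $\gamma\ne2$. If $\gamma>2$, then $a>0$, and $|t|^{a/2}$ is a strict supersolution for $t<0$ that exerts no force. It can therefore pay for a well that traps the agents. If $\gamma<2$, we use a ratchet. In high dimension, the heat equation acts on radial functions almost like a transport equation. A typical agent can then be made to cross a sawtooth profile of $u$. The gentle slopes compress the population more than the steep ones disperse it.

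\medskip
{\bf The ergodic problem. }Time dependence of the coupling is not essential. Consider the system, with unknowns $(u,m)$ and $E\in\R$,
\begin{equation}\label{erg}\tag{EMFG}
\begin{cases}
-\Delta u+H(Du)+E=g(x,m)&\text{ in }\T,\\
-\Delta m-\dive(m\,DH(Du))=0&\text{ in }\T,\qquad m\ge0,\quad\int_\T m=1.
\end{cases}
\end{equation}
For $g=m^r$ it has a classical solution if $r(d-2-\gamma')<\gamma'$, and so for all $r$ when $d\le3$; see \cite{GP,G26}. A regular weight changes this.

\begin{thm}\label{stat}
Let $\gamma>2$ and $d\ge2$. There are $\kappa>d-2$ and $V\in C^\infty(\T)$ with the following property. For every integer $N\ge0$ and every $r>(N+\gamma')/\kappa$ there is $k\in C^N(\T)$, positive except at one point, such that \eqref{erg} with $g=V(x)+k(x)m^r$ has no solution with $u,m\in C^2(\T)$. The same is true for $g=V(x)+k(x)e^m$ with a suitable nonnegative $k\in C^\infty(\T)$.
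\end{thm}

We stress what is not proved here. All our couplings depend on $x$. In Theorems \ref{super} and \ref{sub} their $x$-derivatives grow polynomially in $m$, but faster than $g$ itself, so the second order estimates of \cite{CG} are not available. We do not settle the conjecture for the Hamiltonian \eqref{H} and $g=g(m)$. Our results show that a proof of it cannot rest on monotonicity and growth alone, as the quadratic proof does. We also leave open the borderline case $r=\gamma'/d$, and the exact threshold for $\gamma<2$.

\medskip
{\bf Outline}. Section \ref{prel} attaches a growth exponent to each self-similar supersolution. Section \ref{prof} constructs supersolutions with large exponent. Theorems \ref{super}, \ref{sub} and \ref{weights} are proven in Section \ref{appl}, Theorem \ref{stat} in Section \ref{ergsec}, and Theorem \ref{exist} in Section \ref{exsec}. The appendix contains a gradient bound for Hamilton-Jacobi equations.

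\section{Preliminaries}\label{prel}

We write $A\asymp B$ if $C^{-1}B\le A\le CB$. We set
\[
\ell(x,t)=|x|+|t|^{1/2},\qquad \lambda=e^{1/2},\qquad t_n=-\lambda^{-2n}.
\]
For $\partial^\alpha=\partial_x^\beta\partial_t^j$ we put $|\alpha|=|\beta|+2j$. The torus is identified with $[-\frac12,\frac12)^d$. Note that $a<1$, $(a-1)(\gamma-1)=-1$ and $(a-1)\gamma=a-2=-\gamma'$.

\subsection{Fokker-Planck equations with bounded drift}

For $b$ bounded and measurable, let $S_b(t,s)$ be the solution operator on $\R^d$ of
\begin{equation}\label{fp}
\partial_tm-\Delta m-\dive(mb)=0.
\end{equation}
We use three classical facts, see \cite{A} and \cite[Chapter VI]{Li}.

\begin{itemize}
\item[(F1)] If $|b|\le A\tau^{-1/2}$ on $\R^d\times(s,s+\tau)$, the kernel of $S_b(s+\tau,s)$ lies between $C^{-1}\tau^{-d/2}e^{-C|x-y|^2/\tau}$ and $C\tau^{-d/2}e^{-|x-y|^2/(C\tau)}$, where $C=C(A,d)$.
\item[(F2)] On a cylinder of size $R$ in which $|b|\le A/R$, nonnegative weak solutions satisfy the Harnack inequality. For any $p>0$, their supremum on the concentric cylinder of size $R/2$ with the same top is controlled by their $L^p$ average. The constants do not depend on $R$.
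\item[(F3)] Bounded solutions satisfy $m(t)=e^{(t-s)\Delta}m(s)+\int_s^t\dive\, e^{(t-\tau)\Delta}(mb)(\tau)\,d\tau$. Consequently $S_b(t,s)$ depends continuously on $b\in L^\infty$ in the operator norm of $L^\infty$, and the integral term is H\"older continuous in $x$, with a bound in terms of $\|mb\|_\infty$.
\end{itemize}

\subsection{Profiles and their exponent}

A \emph{profile} is a function $U\in C^\infty(\R^{d+1}\setminus\{0\})$ such that
\begin{equation}\label{profile}
U(\lambda x,\lambda^2t)=\lambda^aU(x,t),\qquad -\partial_tU-\Delta U>0.
\end{equation}
Positive multiples of profiles are profiles. By scaling and compactness,
\begin{equation}\label{Ubounds}
|\partial^\alpha U|\le C_\alpha\ell^{a-|\alpha|},\qquad -\partial_tU-\Delta U\asymp\ell^{-\gamma'}.
\end{equation}
The drift of $U$ is $b_U=|DU|^{\gamma-2}DU$. It is continuous away from the origin, and satisfies $\lambda b_U(\lambda x,\lambda^2t)=b_U(x,t)$ and $|b_U|\le C/\ell$. The \emph{exponent} of $U$ is
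\[
\kappa(U)=\max\Big\{0,\ \lim_{n\to\infty}\frac{\log\|S_{b_U}(t_n,t_0)1\|_\infty}{n\log\lambda}\Big\}.
\]

\begin{lemma}\label{floquet}
The limit above exists. The map $\Lambda\mapsto\kappa(\Lambda U)$ is continuous on $[0,\infty)$ and vanishes at $0$. If $\kappa=\kappa(U)>0$, then \eqref{fp} with $b=b_U$ has a weak solution $M$ on $\R^d\times(-\infty,0)$ such that $M\asymp\ell^{-\kappa}$.
\end{lemma}

\begin{proof}
On the space $C_0(\R^d)$ of continuous functions vanishing at infinity, define the positive operator
\[
P\phi(y)=\big(S_{b_U}(t_1,t_0)\phi\big)(y/\lambda).
\]
By scale invariance, $P^n\phi(y)=(S_{b_U}(t_n,t_0)\phi)(y/\lambda^n)$. By monotone convergence, $\|P^n\|=\|S_{b_U}(t_n,t_0)1\|_\infty$. Hence the limit exists, and $\lambda^{\kappa(U)}=\max\{1,\varrho\}$, where $\varrho$ is the spectral radius of $P$.

Let $P_0$ be the same operator with zero drift, so that $\|P_0\|=1$. On $[t_0,t_1]$ we have $|b_U|\le C/(1+|x|)$. By (F3), the operator $P-P_0$ maps the unit ball to functions that are uniformly H\"older continuous and bounded by $C/(1+|y|)$. It is therefore compact. By the analytic Fredholm theorem, the spectrum of $P$ outside the closed unit disc consists of isolated poles of the resolvent. The spectral radius is upper semicontinuous in the operator norm, and isolated points of the spectrum persist under small perturbations \cite[Section IV.3]{K}. The continuity in $\Lambda$ now follows from (F3).

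Suppose that $\varrho=\lambda^\kappa>1$. We argue as in the Krein-Rutman theorem. Since $P$ is positive, $\varrho$ belongs to its spectrum, so it is a pole. The leading Laurent coefficient of the resolvent at $\varrho$ is a nonzero positive operator with range in $\ker(P-\varrho)$. Hence there is an eigenfunction $\Phi\ge0$, and $\Phi>0$ by (F1). The function $M(t)=S_{b_U}(t,-1)\Phi$ satisfies
\[
M(x,t)=\lambda^\kappa M(\lambda x,\lambda^2t),
\]
and this identity extends it to all $t<0$. It is positive and continuous, and $M\le C|t|^{-\kappa/2}$.

It remains to show that $M\asymp1$ on $\{1\le\ell\le\lambda,\ t<0\}$. Only times close to $0$ need an argument. For these, $\frac12\le|x|\le\lambda$, and $b_U$ is bounded on a larger annulus. The upper bound follows from (F2) with $p<2/\kappa$, for which $|t|^{-p\kappa/2}$ is integrable. The lower bound follows from the Harnack inequality.
\end{proof}

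\section{Profiles that concentrate the density}\label{prof}

In this section $m(t)=S_{b}(t,-1)1$, where $b$ is the drift of the profile under consideration.

\subsection{The superquadratic case}

\begin{prop}\label{psuper}
Let $\gamma>2$ and $d\ge1$. For every $\delta>0$ there is a profile with exponent at least $d-2\delta$.
\end{prop}

\begin{proof}
\textbf{Step 1.} A profile that increases with $|x|$ near the negative time axis. Since $\gamma'<2$, we can set $\beta=(1-\gamma'/2)^{1/2}\in(0,1)$ and
\[
\sigma(z,t)=t^2+\beta t|z|^2+|z|^4,\qquad Z(z,t)=-t\,\sigma^{-\gamma'/4}.
\]
The function $Z$ is smooth away from the origin and homogeneous of degree $a$, and
\[
-\partial_tZ=\sigma^{-\gamma'/4-1}\Big[\beta^2t^2+\Big(1-\frac{\gamma'}4\Big)\beta t|z|^2+|z|^4\Big]>0 .
\]
By homogeneity, $-\partial_tZ-\eps^2\Delta Z>0$ for small $\eps$. Thus $U(x,t)=Z(\eps x,t)$ is a profile.

If $t<0$ and $0<|z|^2<\beta|t|/2$, the radial derivative of $\sigma$ is negative, so that of $Z$ is positive. Take $\eps$ so small that also $8\eps^2<\beta$. In terms of $y=|x|/|t|^{1/2}$, the drift of $\Lambda U$ for $t<0$ is then
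\[
b=\Lambda^{\gamma-1}|t|^{-1/2}\omega(y)\frac{x}{|x|},\qquad\text{with }\omega\ge\omega_0>0\text{ on }[1,2].
\]

\textbf{Step 2.} Trapping. Let $\Psi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$, positive on $[0,2)$, convex on $[\frac32,2]$ and zero on $[2,\infty)$. We claim that for $A$ large
\begin{equation}\label{Psi}
\Psi''+A|\Psi'|+\delta\Psi\ge0\qquad\text{on }[0,\infty).
\end{equation}
This is clear outside $[1,\frac32]$. A zero of $\Psi'$ is a maximum point of $\Psi'$, hence a zero of $\Psi''$. So $\Psi'$ does not vanish on the compact set $[1,\frac32]\cap\{\Psi''+\delta\Psi\le0\}$, and \eqref{Psi} follows.

Put $\psi(x,t)=\Psi(y)$ and choose $\Lambda$ with $\Lambda^{\gamma-1}\omega_0\ge A+d$. Then
\[
|t|\,(\partial_t\psi+\Delta\psi-b\cdot D\psi)=\Psi''+\Big(\frac{d-1}y+\frac y2-\Lambda^{\gamma-1}\omega\Big)\Psi'\ge-\delta\psi .
\]
Testing \eqref{fp} against $\psi$ gives $\frac{d}{dt}\int m\psi\ge-\delta|t|^{-1}\int m\psi$. Therefore $\int m\psi\ge c|t|^\delta$, and $\|m(t)\|_\infty\ge c|t|^{\delta-d/2}$. This means that $\kappa(\Lambda U)\ge d-2\delta$.
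\end{proof}

\subsection{The subquadratic case}

Here we bound the exponent from below by an entropy inequality, in the spirit of Donsker and Varadhan. Let $\Gamma(x,t)=(4\pi|t|)^{-d/2}e^{-|x|^2/(4|t|)}$ for $t<0$.

\begin{lemma}\label{entropy}
For any profile $U$,
\[
\kappa(U)\log\lambda\ge J(U):=\int_{t_0}^{t_1}\int_{\R^d}\Big(\frac{x\cdot b_U}{2|t|}-\frac{|b_U|^2}4\Big)\Gamma\,dxdt .
\]
\end{lemma}

\begin{proof}
Suppose first that $b$ is smooth, with bounded derivatives. Then $\phi=\log m$ satisfies
\[
\partial_t\phi-\Delta\phi=|D\phi|^2+b\cdot D\phi+\dive\, b\ge\dive\, b-\tfrac14|b|^2 .
\]
Integrating against $\Gamma$, which solves the backward heat equation, we get
\[
\log\|m(t_n)\|_\infty\ge\int_{t_0}^{t_n}\int_{\R^d}\Big(\frac{x\cdot b}{2|t|}-\frac{|b|^2}4\Big)\Gamma\,dxdt .
\]
The drift $b_U$ is bounded and uniformly continuous on $\R^d\times[t_0,t_n]$. By mollification and (F3), the inequality holds for $b=b_U$ as well. Its right-hand side then equals $nJ(U)$, by scale invariance.
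\end{proof}

\begin{prop}\label{psub}
Let $1<\gamma<2$. There are $c_\gamma,d_\gamma>0$ such that for every $d\ge d_\gamma$ there is a profile with exponent at least $c_\gamma d$.
\end{prop}

\begin{proof}
All constants in this proof are independent of $d$. Let $\nu=\gamma'/2>1$ and $h(z)=|z|^{\gamma-2}z$. We look for a profile of the form $U(x,t)=W(s,t)$, where $s=|x|^2/(2d)$. In the coordinates $\xi=s+t$ and $\eta=s-t$,
\begin{equation}\label{transport}
-\partial_tU-\Delta U=-2\partial_\xi W-\frac{2s}d\,\partial_s^2W .
\end{equation}

\textbf{Step 1.} The profile. Let
\[
W_0=\int_\xi^\infty(\zeta^2+\eta^2)^{-\nu/2}\,d\zeta .
\]
This function is smooth off the ray $\{\eta=0,\ \xi\le0\}$, which meets the half plane $\{s\ge0\}$ only at the origin. It is homogeneous of degree $1-\nu=a/2$ in $(s,t)$. On the ray $\{\xi=0,\ \eta>0\}$ we have $\partial_sW_0=-C_0\eta^{-\nu}$ for some $C_0>0$.

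Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. Let $\psi\ge0$ be smooth and $1$-periodic; it is chosen in Step 2. Define
\[
W=W_0+\eta^{1-\nu}\psi(\log\eta)\,\chi(\xi/\eta)\quad\text{for }t<0,\qquad W=W_0\quad\text{for }t\ge0 .
\]
Then $W$ is smooth on $\{s\ge0\}\setminus\{0\}$, and $W(es,et)=e^{a/2}W(s,t)$. In particular $|\partial_s^jW|\le C(s+|t|)^{1-\nu-j}$ for $j=1,2$. Since $\psi\ge0$ and $\chi'\le0$, we have $-\partial_\xi W\ge(\xi^2+\eta^2)^{-\nu/2}$. By \eqref{transport}, $U$ is a profile for all large $d$.

\textbf{Step 2.} The ratchet. On the ray $\xi=0$ we have
\[
\partial_sW=\eta^{-\nu}z(\log\eta),\qquad z=\psi'-(\nu-1)\psi-C_0 .
\]
For small $\delta>0$, choose $\psi$ with $\psi(\theta)=2C_0e^{\nu\theta}$ on $[0,1-\delta]$ and $\psi+\delta|\psi'|\le C$, where $C$ does not depend on $\delta$. Then $z\ge C_0$ on $[0,1-\delta]$, and $|z|\le C/\delta$ on $[1-\delta,1]$. Hence
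\[
I:=2^{-\gamma/2}\int_0^1h(z(\theta))\,d\theta\ge2^{-\gamma/2}\big((1-\delta)C_0^{\gamma-1}-C\delta^{2-\gamma}\big).
\]
Since $\gamma<2$, we can fix $\delta$ so that $I>0$.

\textbf{Step 3.} The exponent. Given $K>0$, define $\Lambda$ by $\Lambda^{\gamma-1}(2/d)^{(\gamma-2)/2}=K$. The drift of $\Lambda U$ is $b=Ks^{(\gamma-2)/2}h(\partial_sW)\,x/d$. Using $\nu(\gamma-1)=\gamma/2$, we find for $t<0$
\[
\frac{x\cdot b}{2|t|}=\frac K{|t|}\,s^{\gamma/2}h(\partial_sW),\qquad |b|^2=\frac{2K^2}d\,s^{\gamma-1}|\partial_sW|^{2\gamma-2}\le\frac{CK^2}{d\,|t|} .
\]
The function $s^{\gamma/2}h(\partial_sW)$ is bounded and continuous for $t<0$. Under the probability measure $\Gamma(x,t)\,dx$, the ratio $s/|t|$ is the average of the squares of $d$ independent standard Gaussian variables. It therefore tends to $1$ in probability as $d\to\infty$. By dominated convergence,
\[
\int_{t_0}^{t_1}\int_{\R^d}\frac{s^{\gamma/2}h(\partial_sW)}{|t|}\,\Gamma\,dxdt\ \longrightarrow\ \int_{1/e}^1\tau^{\gamma/2-1}h\big(\partial_sW(\tau,-\tau)\big)\,d\tau=I .
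\]
So for large $d$ and every $K>0$ we have $J(\Lambda U)\ge KI/2-C_1K^2/d$. The choice $K=Id/(4C_1)$ gives $J(\Lambda U)\ge I^2d/(16C_1)$, and Lemma \ref{entropy} concludes the proof.
\end{proof}

We may assume that $c_\gamma\le\frac12$ and $d_\gamma\ge2\gamma'$. Set
\[
\kappa_*=d\quad\text{if }\gamma>2,\qquad\qquad\kappa_*=c_\gamma d\quad\text{if }\gamma<2\text{ and }d\ge d_\gamma .
\]
The two propositions and the continuity statement in Lemma \ref{floquet} yield the following.

\begin{cor}\label{allexp}
Every $\kappa\in(0,\kappa_*)$ is the exponent of some profile, and satisfies $\kappa<\min\{d,d+a\}$.
\end{cor}

\section{Applications to time-dependent Mean Field Games}\label{appl}

We translate time so that the singular point is the origin, and work on $Q=\T\times[-T/2,T/2]$. Fix $\kappa\in(0,\kappa_*)$ and a profile $U$ with exponent $\kappa$. Let $\chi$ be a smooth function, compactly supported in $B_{1/4}\times(-T/2,T/2)$ and equal to $1$ near the origin. Define
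\[
u=\chi U,\qquad b=DH(Du),\qquad f=-\partial_tu-\Delta u+H(Du).
\]
These functions are smooth on $Q\setminus\{0\}$, and $u(T/2)=0$. By \eqref{Ubounds}, $|b|\le C/\ell$, and $f\asymp\ell^{-\gamma'}$ near the origin.

\subsection{The singular density}

\begin{prop}\label{density}
There is a solution $m\in C^\infty(Q\setminus\{0\})$ of \eqref{fp} on $Q\setminus\{0\}$ with $m(-T/2)\equiv1$ and $m\asymp\ell^{-\kappa}$. Moreover, for every $\alpha$,
\begin{equation}\label{der}
|\partial^\alpha m|\le C_\alpha\ell^{-\kappa-\gamma'|\alpha|},\qquad|\partial^\alpha f|\le C_\alpha\ell^{-\gamma'-\gamma'|\alpha|}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1.} Comparison with the self-similar solution. In this step we regard $b$ as a compactly supported field on $\R^d\times\R$. We have
\[
\big|DH(p)-|p|^{\gamma-2}p\big|\le C(1+|p|)^{(\gamma-2)^+}.
\]
Setting $\eps=\min\{1,1/(\gamma-1)\}$, we deduce that on $\R^d\times[t_n,t_{n+1}]$, $n\ge0$,
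\[
|b|\le C\lambda^n,\qquad|b-b_U|\le C\lambda^{n(1-\eps)}.
\]
Let $M$ be given by Lemma \ref{floquet}. On this time interval $M\asymp\omega_n:=(|x|+\lambda^{-n})^{-\kappa}$. By (F3), the function $z(t)=S_b(t,t_n)M(t_n)-M(t)$ satisfies
\[
z(t)=\int_{t_n}^t\dive\, e^{(t-\tau)\Delta}\big(zb+M(b-b_U)\big)\,d\tau .
\]
Since $\omega_n(x-y)\le(1+\lambda^n|y|)^\kappa\omega_n(x)$, the quantity $N(t)=\sup|z(t)|/\omega_n$ is bounded by (F1), and it satisfies
\[
N(t)\le C\lambda^n\int_{t_n}^t(t-\tau)^{-1/2}\big(N(\tau)+\lambda^{-n\eps}\big)\,d\tau .
\]
The interval has length at most $\lambda^{-2n}$, so the singular Gronwall lemma gives $N\le C\lambda^{-n\eps}$. In other words,
\[
(1-C\lambda^{-n\eps})M(t)\le S_b(t,t_n)M(t_n)\le(1+C\lambda^{-n\eps})M(t)\qquad\text{for }t\in[t_n,t_{n+1}].
\]
The operators $S_b$ are positive and $\sum_n\lambda^{-n\eps}<\infty$. Hence, if $n_0$ is large, $\tilde m(t)=S_b(t,t_{n_0})M(t_{n_0})$ satisfies $\tilde m\asymp\ell^{-\kappa}$ on $\R^d\times[t_{n_0},0)$. We also take $n_0$ so large that $t_{n_0}>-T/2$.

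\textbf{Step 2.} Negative times. For $t<0$, let $m$ be the solution of \eqref{fp} on $\T$ with $m(-T/2)\equiv1$. It is smooth and positive, and has unit mass. By (F2) with $p=1$ and the Harnack inequality, $m\asymp1$ outside any neighbourhood of $x=0$, up to $t=0$. Therefore $m\asymp\tilde m$ on the parabolic boundary of $B_{1/3}\times(t_{n_0},0)$. In this cylinder $m$ and $\tilde m$ solve the same equation, whose coefficients are smooth for $t<0$. The comparison principle gives $m\asymp\ell^{-\kappa}$ for $t<0$.

By interior regularity, $m$ extends smoothly to $\{t=0,\ x\neq0\}$, and $m(\cdot,0)\asymp|x|^{-\kappa}$. Since $\kappa<d$, we also have $m(t)\to m(0)$ in $L^1(\T)$ as $t\uparrow0$.

\textbf{Step 3.} Positive times. Extend $b$ and $m(\cdot,0)$ periodically. For $y\notin\mathbb Z^d$, let $X^y$ solve
\[
dX_t=-b(X_t,t)\,dt+\sqrt2\,d\mathcal W_t,\qquad X_0=y,
\]
where $\mathcal W$ is a Brownian motion. Denote by $p_t(y,x)$ the density of $X_t^y$, and set $m(x,t)=\int_{\R^d} p_t(y,x)m(y,0)\,dy$ for $t>0$. This function solves \eqref{fp} for $t>0$, and it is weakly continuous at $t=0$. So $m$ is a distributional solution on $Q\setminus\{0\}$, and hence it is smooth there.

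Since $|b|\le Ct^{-1/2}$, we have $|X^y_{t/2}-y-\sqrt2\,\mathcal W_{t/2}|\le C\sqrt t$. We combine this with the Markov property and with (F1) on $(t/2,t)$. The result is
\[
p_t(y,x)\le Ct^{-d/2}e^{-|x-y|^2/(Ct)}\quad\text{for all }x,y,\qquad p_t(y,x)\ge C^{-1}t^{-d/2}\quad\text{if }|x-y|\le\sqrt t .
\]
As $m(\cdot,0)\asymp|x|^{-\kappa}$ and $\kappa<d$, these bounds give $m\asymp\ell^{-\kappa}$ for $t>0$.

\textbf{Step 4.} Derivatives. For $|\alpha|\ge1$ we have $|\partial^\alpha Du|\le C\ell^{1-\gamma'-|\alpha|}\le C\ell^{-\gamma'|\alpha|}$. For $j\ge1$ we have $|D^jH(Du)|\le C/\ell$. The chain rule gives the bound on $f$ in \eqref{der}, and also $|\partial^\alpha b|\le C\ell^{-1-\gamma'|\alpha|}$. Around a point close to the origin, rescale \eqref{fp} to a cylinder of size $\ell^{\gamma'}\ll\ell$. The rescaled drift is bounded in every $C^j$, so Schauder estimates give the bound on $m$.
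\end{proof}

\subsection{Non-existence of classical solutions}

The next lemma is a localized form of the uniqueness argument of Lasry and Lions \cite{LL}.

\begin{lemma}\label{unique}
Let $g$ be continuous and nondecreasing in its last variable, and suppose that $g(x,t,m(x,t))=f(x,t)$ on $Q\setminus\{0\}$. Then \eqref{mfg}, with $m_0\equiv1$ and $u_T\equiv0$, has no classical solution.
\end{lemma}

\begin{proof}
Let $(v,n)$ be a classical solution, and set $w=u-v$, $\mu=m-n$ and $\tilde b=DH(Dv)$. Let $\zeta$ be a cut-off with $0\le\zeta\le1$, equal to $0$ on $\{\ell\le\delta\}$ and to $1$ on $\{\ell\ge2\delta\}$, such that $|\partial^\alpha\zeta|\le C\delta^{-|\alpha|}$. Write
\[
\mathcal B(p,q)=H(q)-H(p)-DH(p)\cdot(q-p),
\]
which is positive for $p\ne q$. We test the difference of the Fokker-Planck equations against $\zeta w$, and use the Hamilton-Jacobi equations. This gives
\begin{multline}\label{LLid}
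\iint_Q\zeta\Big[\big(g(\cdot,m)-g(\cdot,n)\big)\mu+m\,\mathcal B(Du,Dv)+n\,\mathcal B(Dv,Du)\Big]\\
=\iint_Q\mu\,(w\,\partial_t\zeta+w\Delta\zeta+2Dw\cdot D\zeta)-w\,(mb-n\tilde b)\cdot D\zeta .
\end{multline}
The set $\{\delta\le\ell\le2\delta\}$ has measure $C\delta^{d+2}$. On it,
\[
m+n\le C\delta^{-\kappa},\qquad|w|\le C(1+\delta^a),\qquad|Dw|\le C\delta^{a-1},\qquad|b|+|\tilde b|\le C/\delta .
\]
So the right-hand side of \eqref{LLid} is $O(\delta^{d-\kappa}+\delta^{d+a-\kappa})$. This tends to zero by Corollary \ref{allexp}. The three terms on the left are nonnegative and $m>0$, so $Du=Dv$ on $Q\setminus\{0\}$.

Now $DU\not\equiv0$, because $\kappa>0$, and $DU$ scales with the negative degree $a-1$. Hence $Du$ is unbounded, whereas $Dv$ is bounded. This is a contradiction.
\end{proof}

Let $0\le\chi_0\le1$ be a smooth function equal to $1$ near the origin, and supported where $f\asymp\ell^{-\gamma'}$. We split
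\begin{equation}\label{split}
f=V+\tilde f,\qquad\tilde f=\chi_0f+1-\chi_0 .
\end{equation}
Then $V\in C^\infty(Q)$ and $\tilde f\asymp\ell^{-\gamma'}$. For $\gamma<2$, we fix $C_\gamma>\max\{d_\gamma,\gamma'/c_\gamma\}$.

\begin{proof}[Proof of Theorems \ref{super} and \ref{sub}]
The assumptions say that $\kappa=\gamma'/r$ belongs to $(0,\kappa_*)$. With this choice of $\kappa$, the function $k=\tilde f/m^r$ is smooth on $Q\setminus\{0\}$ and $k\asymp1$. Let $k_0=\frac12\inf k$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $[0,\frac12]$ and $\vartheta=1$ on $[1,\infty)$. For $\mu\ge0$ define
\begin{equation}\label{gdef}
g(x,t,\mu)=V(x,t)+k_0\mu^r+\big(k(x,t)-k_0\big)\,\mu^r\,\vartheta\Big(\frac{\mu}{m(x,t)}\Big).
\end{equation}
The last term vanishes for $\mu\le m(x,t)/2$. Since $\inf m>0$ and $m\to\infty$ at the origin, this term, set equal to zero at $(x,t)=0$, belongs to $C^\infty(Q\times[0,\infty))$. Its $\mu$-derivative lies between $0$ and $C\mu^{r-1}$. So $g$ satisfies \eqref{M}. Moreover $g(\cdot,m)=f$, and Lemma \ref{unique} applies.

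Finally, $mH(Du)$ and $mf$ are $O(\ell^{-\kappa-\gamma'})$, and $\kappa+\gamma'<d+2$, so they are integrable. If we multiply test functions by the cut-off $\zeta$, the errors in the two equations are $O(\delta^{d+a})$ and $O(\delta^{d-\kappa})$. Hence $(u,m)$ is a distributional solution across the origin.
\end{proof}

\begin{rem}
Where the last term of \eqref{gdef} is nonzero, $\ell^{-\gamma'}\le C\mu^r$. By \eqref{der}, it follows that $|\partial^\alpha g|\le C_\alpha(1+\mu)^{r(1+|\alpha|)}$. So all derivatives of $g$ in $(x,t)$ have polynomial growth.
\end{rem}

\begin{proof}[Proof of Theorem \ref{weights}]
Choose $\kappa<\kappa_*$ with $r\kappa>(2N+1)\gamma'$. Set $k=\tilde f/m^r$, with $k=0$ at the origin. By \eqref{der},
\[
|\partial^\alpha k|\le C\ell^{r\kappa-\gamma'(1+|\alpha|)}.
\]
Thus all derivatives of order at most $N$ in $(x,t)$ tend to zero at the origin, and $k\in C^N(Q)$. For the exponential coupling, set $k=\tilde fe^{-m}$. Since $m\asymp\ell^{-\kappa}$, all derivatives of this function tend to zero at the origin. In both cases Lemma \ref{unique} applies.
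\end{proof}

\section{The ergodic problem}\label{ergsec}

In the stationary setting, a function with $-\Delta u+H(Du)>H(0)$ has no local minima. The well of Proposition \ref{psuper} is therefore replaced by a valley that descends towards the origin. We write $x=\rho\theta$, with $\rho=|x|$ and $\theta\in\mathbb S^{d-1}$, and denote by $\nabla$ and $\Delta_{\mathbb S}$ the gradient and the Laplacian on the sphere.

\begin{proof}[Proof of Theorem \ref{stat}]
\textbf{Step 1.} The value function. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. For $0<\delta\le\frac14$, set
\[
y(\theta_1)=8\theta_1-\zeta\big((\theta_1-\tfrac12)/\delta\big),\qquad U=\rho^ay(\theta_1).
\]
Then $|DU|=\rho^{a-1}q(\theta_1)$, where $q^2=a^2y^2+(1-\theta_1^2)(y')^2$. The function $y$ vanishes only at $\theta_1=0$, and $y'(0)=8$. So $q>0$. Also, $y\ge3$ for $\theta_1\ge\frac12$. Define
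\[
\Phi(\theta_1)=\int_{-1}^{\theta_1}q^{\gamma-2}y' .
\]
On $[-1,\frac12]$ the function $\Phi$ is nonnegative and does not depend on $\delta$. On $[\frac12,\frac12+\delta]$ we have $y'\le8$ and $\int(y')^-\ge1-8\delta$. By Jensen's inequality, for small $\delta$,
\[
\Phi(\tfrac12+\delta)\le C-c\int_{1/2}^{1/2+\delta}\big((y')^-\big)^{\gamma-1}\le C-c'\delta^{2-\gamma}.
\]
Since $\gamma>2$, we can fix $\delta$ so that this is negative. Then $y\ge3$ at every global minimum point of $\Phi$.

Let $K=\Lambda^{\gamma-1}$. The field $|D(\Lambda U)|^{\gamma-2}D(\Lambda U)$ equals
\[
b^\infty=K\rho^{-1}\big(aq^{\gamma-2}y\,\theta+\nabla\Phi\big).
\]
As $K\to\infty$, the probability measure on $\mathbb S^{d-1}$ with density proportional to $e^{-K\Phi}$ concentrates on the minimum points of $\Phi$. We can therefore fix $\Lambda$ so large that the average of
\[
R=d-2-Kaq^{\gamma-2}y
\]
for this measure is a negative number $-c_0$. We also require $\frac1\gamma|D(\Lambda U)|^\gamma>\Delta(\Lambda U)$, which holds for large $\Lambda$ because $q>0$.

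Let $u$ be smooth on $\T\setminus\{0\}$ and equal to $\Lambda U$ near $0$. Set
\[
b=DH(Du),\qquad f=-\Delta u+H(Du),\qquad\mathcal A=\Delta-b\cdot D .
\]
Near the origin we have $|Du|\asymp\rho^{a-1}$, and hence
\begin{equation}\label{statb}
f\asymp\rho^{-\gamma'},\qquad|D^jf|\le C\rho^{-\gamma'-j},\qquad|D^jb|\le C\rho^{-1-j},\qquad b-b^\infty=o(\rho^{-1}).
\end{equation}

\textbf{Step 2.} A Lyapunov function. We follow the method of Khasminskii \cite{Kh}. By the Fredholm alternative, there is a smooth $\Theta$ on the sphere with
\[
\Delta_{\mathbb S}\Theta-K\nabla\Phi\cdot\nabla\Theta+R=-c_0 .
\]
The function $h=\rho^\eps(1+\eps\Theta)$ satisfies $\Delta h-b^\infty\cdot Dh=\rho^{\eps-2}(-c_0\eps+O(\eps^2))$. Fix $\eps>0$ small. By \eqref{statb}, in some punctured ball $B_{\rho_0}\setminus\{0\}$ we have
\[
\mathcal Ah\le0,\qquad h\asymp\rho^\eps,\qquad|Dh|\asymp\rho^{\eps-1}.
\]
We set $\kappa=d-2+\eps$.

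\textbf{Step 3.} The density. Cut $b$ off smoothly in $B_{1/j}$, and let $m_j$ be the positive stationary solution of \eqref{fp} for this drift, normalized to be $1$ at a fixed point other than $0$. The set $\T\setminus\{0\}$ is connected. By the Harnack inequality and elliptic regularity, a subsequence converges locally to a positive $m\in C^\infty(\T\setminus\{0\})$ such that
\begin{equation}\label{inv}
\int_\T m\,\mathcal A\varphi=0\qquad\text{for all smooth $\varphi$ that are constant near }0 .
\end{equation}
By \eqref{statb}, the Harnack inequality holds on all dyadic annuli with the same constant, and $|D^jm|\le C\rho^{-j}m$.

Fix $h_0$ such that $\{h\le2h_0\}$ is compactly contained in $B_{\rho_0}$. For small $\tau$, let $\Xi$ be smooth and nondecreasing, with $\Xi'=1$ on $[2\tau,h_0]$, $\Xi'=0$ outside $[\tau,2h_0]$, and $\Xi''\le C/\tau$. On $[h_0,2h_0]$ we take $\Xi'$ nonincreasing and independent of $\tau$. Use $\varphi=\Xi(h)$ in \eqref{inv}, extended by a constant outside $B_{\rho_0}$. Since $\mathcal Ah\le0$, we obtain
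\[
\frac C\tau\int_{\{\tau<h<2\tau\}}m|Dh|^2\ge\int_{\{h_0<h<2h_0\}}m\,|\Xi''(h)||Dh|^2=c>0 .
\]
With $\tau=\rho^\eps$ and the Harnack inequality, this gives
\begin{equation}\label{lower}
m\ge c\rho^{-\kappa}.
\end{equation}

Next, convexity of $H$ gives $-\mathcal Au=f+b\cdot Du-H(Du)\ge f-H(0)$, and this is at least $c\rho^{-\gamma'}$ near $0$. Now let $\Xi$ be smooth and convex, with $\Xi=0$ on $(-\infty,\tau]$ and $\Xi'=1$ on $[2\tau,\infty)$. Since $a>0$, the function $\Xi(-u)$ vanishes near the origin. Let $\chi_1$ be a fixed cut-off with small support, equal to $1$ near $0$. Using $\varphi=\chi_1\Xi(-u)$ in \eqref{inv}, we find
\[
\int_{\{u<-2\tau\}}\chi_1m\rho^{-\gamma'}\le C\qquad\text{uniformly in }\tau .
\]
Near the origin $\{u<0\}=\{x_1<0\}$. Letting $\tau\to0$ and using the Harnack inequality once more, we conclude that
\begin{equation}\label{energy}
\int_\T m\rho^{-\gamma'}<\infty .
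\end{equation}
In particular we can normalize $m$ so that $\int m=1$.

\textbf{Step 4.} Conclusion. Split $f=V+\tilde f$ as in \eqref{split}, and set $k=\tilde f/m^r$. By \eqref{statb} and \eqref{lower}, $|D^jk|\le C\rho^{r\kappa-\gamma'-j}$. So $k\in C^N(\T)$, with $k(0)=0$. Likewise $k=\tilde fe^{-m}$ is of class $C^\infty$, because $|D^jk|\le C\rho^{-\gamma'-j}(1+m)^je^{-m}$. In both cases $(u,m,0)$ solves \eqref{erg} away from the origin.

Suppose that $(v,n,E)$ is a classical solution. We may assume that $v(0)=0$, so that $|w|+\rho|Dw|\le C\rho^a$ for $w=u-v$. We repeat the proof of \eqref{LLid}, with a cut-off $\zeta_\tau$ equal to $0$ in $B_\tau$ and to $1$ outside $B_{2\tau}$. This is allowed by \eqref{inv}. The right-hand side is now at most
\[
C\int_{B_{2\tau}}(m+n)\rho^{-\gamma'}+|E|\,\Big|\int_\T\zeta_\tau(m-n)\Big| .
\]
This tends to zero as $\tau\to0$, by \eqref{energy}, because $\gamma'<d$ and $\int m=\int n$. Hence $Du=Dv$, which is impossible since $|Du|\asymp\rho^{a-1}$.
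\end{proof}

\section{Existence below the threshold}\label{exsec}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $X=C^{1/2,1/4}(\overline Q_T)$. For $\mu\in X$, let $u$ solve the Hamilton-Jacobi equation with right-hand side $g(x,t,\mu^+)$ and terminal datum $u_T$. In view of the a priori gradient bound of Lemma \ref{grad}, standard theory \cite{LSU} gives a unique solution, with H\"older continuous $D^2u$ and $\partial_tu$. Let $m=\mathcal T\mu$ be the classical solution of \eqref{fp} with $b=DH(Du)$ and $m(0)=m_0$. The map $\mathcal T:X\to X$ is continuous and compact, and $\|m\|_X$ is controlled by $\|b\|_\infty$ and the data.

By Schaefer's fixed point theorem, it suffices to bound the solutions of $\mu=\sigma\mathcal T\mu$, $\sigma\in[0,1]$. For these, the right-hand side is $f=g(x,t,\sigma m)$. By Lemma \ref{grad}, we only need to bound $\|m\|_\infty$.

\smallskip
{\it Case (i). }We apply (F1) on time intervals of length at most $(1+\|b\|_\infty)^{-2}$, and use $\int m(t)=1$. Together with Lemma \ref{grad}, this gives
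\[
\|m\|_\infty\le C(1+\|b\|_\infty)^d\le C(1+\|f\|_\infty)^{d(\gamma-1)(1/\gamma+\eps)}\le C(1+\|m\|_\infty)^{rd(\gamma-1)(1/\gamma+\eps)}.
\]
Since $rd<\gamma'$, the last exponent is less than $1$ for small $\eps$. The bound follows.

\smallskip
{\it Case (ii). }As in \cite{CLLP}, set $w=e^{-u/2}$ and $\psi=m/w$. Then
\[
-\partial_tw-\Delta w+\tfrac12\big(f-\tfrac12\big)w=0,\qquad\partial_t\psi-\Delta\psi+\tfrac12\big(f-\tfrac12\big)\psi=0 .
\]
Since $f$ is bounded from below, the maximum principle bounds $w$ and $\psi$ from above. Hence it bounds $m=w\psi$.
\end{proof}

\appendix
\section{A gradient bound}

The proof of the next lemma uses the bending of optimal trajectories employed in \cite{C25}. We need the resulting bound with an almost optimal power of $\|f\|_\infty$.

\begin{lemma}\label{grad}
Let $\gamma>1$ and $\eps>0$. Let $u\in C^{2,1}(\overline Q_T)$ solve $-\partial_tu-\Delta u+H(Du)=f$, with $u(T)=u_T$. Then
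\[
\|Du\|_\infty\le C(1+\|f\|_\infty)^{1/\gamma+\eps},
\]
where $C$ depends only on $\eps,\gamma,d$ and $\|u_T\|_{C^2}$.
\end{lemma}

\begin{proof}
Regard $u$ as a periodic function on $\R^d$. For $t>T$, set $u=u_T$ and $f=-\Delta u_T+H(Du_T)$. Let $F=1+\sup|f|$ and
\[
\omega(h)=\sup\{|u(x,t)-u(y,t)|:\ |x-y|\le h,\ t\ge0\}.
\]
The Legendre transform $L$ of $H$ satisfies $L(v)\ge C^{-1}|v|^{\gamma'}-C$ and $|DL(v)|\le C(1+|v|)^{\gamma'-1}$. Let $v_s$ be a bounded adapted control, and let $dY_s=-v_s\,ds+\sqrt2\,d\mathcal W_s$ with $Y_t=x$. By It\^o's formula, for $\tau>0$,
\begin{equation}\label{control}
u(x,t)\le\E\Big[\int_t^{t+\tau}\big(L(v_s)+f(Y_s,s)\big)\,ds+u(Y_{t+\tau},t+\tau)\Big].
\end{equation}
Equality holds for the feedback control $b_s=DH(Du(Y_s,s))$. Define $\bar b$ by
\[
\bar b^{\gamma'}=\sup_{x,t}\frac1\tau\,\E\int_t^{t+\tau}|b_s|^{\gamma'}ds .
\]

\textbf{Step 1.} A H\"older bound. Fix $\theta\in(0,1)$, and let $S=\sup_{h>0}\omega(h)h^{-\theta}$. We may assume that $S>0$. The supremum is then attained at some $h\in(0,\sqrt d\,]$, and we set $p=\omega(h)/h=Sh^{\theta-1}$.

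First compare $b_s$ with the zero control. The two endpoints differ by $\int b_s\,ds$, so \eqref{control} and Jensen's inequality give
\[
\tau\bar b^{\gamma'}\le C\tau F+CS(\tau\bar b)^\theta .
\]
Next, start from $x+\xi$, with $|\xi|\le h$, and use the control $b_s+\xi/\tau$. At time $t+\tau$ this trajectory meets the optimal one issued from $x$. Hence
\[
\omega(h)\le2\tau F+Ch\,(1+\bar b+h/\tau)^{\gamma'-1}.
\]
For $\Lambda>1$, take $\tau=\Lambda hp^{1-\gamma}$ and put $z=\bar b\,p^{1-\gamma}$. The two inequalities become
\[
z^{\gamma'}\le CFp^{-\gamma}+C\Lambda^{\theta-1}z^\theta,\qquad1\le2\Lambda Fp^{-\gamma}+C\big(p^{1-\gamma}+z+\Lambda^{-1}\big)^{\gamma'-1}.
\]
Suppose that $Fp^{-\gamma}\le\Lambda^{-2}$. For $\Lambda$ large, the first inequality makes $z$ small, and $F\ge1$ makes $p^{1-\gamma}$ small. This contradicts the second inequality. Therefore $p^\gamma\le CF$, and $S\le CF^{1/\gamma}$.

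\textbf{Step 2.} The Lipschitz bound. Let $G=\|Du\|_\infty$. We may assume that $G^\gamma\ge F$. For any $R>0$, Duhamel's formula on $(t,t+R^2)$ gives
\[
G\le CSR^{\theta-1}+CRG^\gamma .
\]
With $R=cG^{1-\gamma}$ and $c$ small, we obtain $G^{1-(\gamma-1)(1-\theta)}\le CF^{1/\gamma}$. It remains to choose $\theta$ close to $1$.
\end{proof}

\end{document}
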